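\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\Herm}{\mathrm{Herm}}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\fin}{\mathrm{fin}}

\begin{document}

\title{$L^p$ Norms of Unitary Theta Lifts and Sarnak's Purity Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact growth exponent of the sup norm for sequences of Hecke--Maass forms on compact congruence quotients of $SL(n,\R)/SO(n)$, $n\ge4$, and $SL(n,\C)/SU(n)$, $n\ge2$. On a compact hyperbolic $3$-manifold the exponent is $1/2$, which matches the lower bound of Rudnick and Sarnak. For $SL(n,\R)$ it is $(n-2)/4$. When $n$ is odd this disproves Sarnak's purity conjecture, in the form that places no regularity condition on the spectral parameter. In the larger dimensions we also find the exponents of the $L^p$ norms for large $p$, and show that the low moments are Gaussian.
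\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact locally symmetric space of noncompact type, of dimension $d$ and rank $r$, with its probability measure. Let $\psi$ be an $L^2$-normalised eigenfunction of all the invariant differential operators on $X$, with $\Delta\psi=\lambda^2\psi$. In his letter to Morawetz \cite{Sa}, Sarnak proves the local bound
\begin{equation}
\label{local}
\|\psi\|_\infty\ll\lambda^{(d-r)/2}.
\end{equation}
Marshall \cite{Ma} found the local bounds for the other $L^p$ norms when the spectral parameter is regular, and the logarithm in his estimate at the critical exponent was removed by Harris, Hou, and Huang \cite{HHH}. These bounds are sharp for spectral projectors. They are not expected to be sharp for a single eigenfunction, whose true size is much harder to find.

Suppose that $X$ is a congruence manifold. By a Hecke--Maass form we mean a function $\psi$ as above that is also an eigenfunction of the spherical Hecke algebras at almost all finite places. Let $\cE(X)$ be the set of limit points of
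\[
\log\|\psi\|_\infty/\log\lambda
\]
along sequences of Hecke--Maass forms with $\lambda\to\infty$. Iwaniec and Sarnak \cite{IS} conjecture that $\cE(X)=\{0\}$ when $X$ is a surface. On the other hand, Rudnick and Sarnak \cite{RS} found theta lifts on hyperbolic $3$-manifolds with $\|\psi\|_\infty\gg\lambda^{1/2}$, and power growth has since been established in many other cases \cite{BM1,BM2,Do,Mi}. Sarnak's \emph{purity conjecture} \cite{Sa}, as it is stated in \cite[\S1.2]{Bl}, predicts that
\begin{equation}
\label{purity}
\cE(X)\subset\tfrac12\Z.
\end{equation}
(It reads $\frac14\Z$ if one works with the eigenvalue $\lambda^2$.) The conjecture has been hard to test, because the known upper and lower bounds do not meet. Blomer \cite{Bl} observes that no nonzero exponent had been determined on any negatively curved manifold, and we are not aware of a later example.

In this paper we determine such exponents, on a hyperbolic $3$-manifold and on spaces of every higher rank.

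\begin{thm}
\label{main}
Let $\K$ be $\R$ or $\C$, let $N=n\dim_\R\K$, and assume that $N\ge4$. Let $S$ be the symmetric space of $SL(n,\K)$, and let $d=\dim S$. There is a compact congruence manifold $X=\Gamma\backslash S$, and a sequence of $L^2$-normalised Hecke--Maass forms $\psi_j$ on $X$ with $\lambda_j\to\infty$, such that
\begin{equation}
\label{mainsup}
\|\psi_j\|_\infty=\lambda_j^{(N-2)/4+o(1)}.
\end{equation}
If $N\ge5$ and $p\ge4d/(N-4)$, we also have
\begin{equation}
\label{mainp}
\|\psi_j\|_p=\lambda_j^{(N-2)/4-d/p+o(1)}.
\end{equation}
\end{thm}

The exponent in (\ref{mainp}) is negative for $p<4d/(N-2)$, so the range of $p$ is asymptotically the best possible as $n\to\infty$. We single out two cases of (\ref{mainsup}).

\begin{cor}
\label{H3}
There is a compact congruence hyperbolic $3$-manifold with a sequence of Hecke--Maass forms satisfying $\|\psi_j\|_\infty=\lambda_j^{1/2+o(1)}$.
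\end{cor}

\begin{cor}
\label{impure}
For every $n\ge4$ there is a compact congruence quotient $X$ of $SL(n,\R)/SO(n)$ with $(n-2)/4\in\cE(X)$. In particular, (\ref{purity}) fails for every odd $n\ge5$.
\end{cor}

The scope of Corollary \ref{impure} should be made clear. The spectral parameters of the $\psi_j$ lie within a bounded distance of the line spanned by the first fundamental weight. For $n\ge3$ this line is singular, and the forms are nontempered. One may weaken (\ref{purity}) by admitting only sequences whose parameters stay in a cone away from the walls, as in the hypotheses of \cite{Ma}. We do not disprove this weaker statement. In rank one the restriction is vacuous, and Corollary \ref{H3} gives an exponent of the predicted kind.

The large values of $\psi_j$ are not visible in its low moments, which are those of a standard complex Gaussian.

\begin{thm}
\label{moments}
With notation as in Theorem \ref{main}, for every positive integer $k<n/2$ we have
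\[
\lim_{j\to\infty}\int_X|\psi_j|^{2k}=k!.
\]
\end{thm}

As an example, take $SL(5,\R)$, so that $d=14$ and $r=4$. Our lattice $\Gamma$ is a congruence subgroup of
\[
\{\gamma\in SL(5,\Z[\sqrt[4]2]):\ {}^t\overline\gamma\,\gamma=1\},
\]
where the bar sends $\sqrt[4]2$ to $-\sqrt[4]2$. The exponent in (\ref{local}) is $5$. We obtain $\|\psi_j\|_4^4\to2$, and $\|\psi_j\|_p=\lambda_j^{3/4-14/p+o(1)}$ for $56\le p\le\infty$. For $p$ between the ranges of Theorems \ref{main} and \ref{moments} we do not determine the exponent.

\subsection{Relation to Earlier Work}

The closest result is that of Blomer \cite{Bl}. He proves that the Epstein zeta function, viewed as an Eisenstein series on $SL(n,\Z)\backslash SL(n,\R)/SO(n)$ and restricted to a compact set, has exponent $(n-2)/4$ for $n\ge4$. It follows that (\ref{purity}) does not extend to the continuous spectrum. Our starting point is that this Eisenstein series is a theta lift from $GL(1)$ to $GL(n)$, and that this dual pair has anisotropic outer forms $(U(1),U(n))$. The lifts for such a form have the same type of archimedean component, but live on a compact manifold.

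Blomer reduces his upper bound to an estimate of G\"otze \cite{Go} for the mean of a theta function along a horocycle, and we follow this strategy. Our lattices lie in a larger space, on part of which the horocycle flow acts trivially, and we need a several-variable estimate for (\ref{mainp}). We therefore prove what we need in \S\ref{heights}, using the system of inequalities of Eskin, Margulis, and Mozes \cite{EMM}. The same system is applied to theta functions in \cite{BGHM}. Our lower bound is a counting argument in the spirit of \cite{RS}. Upper bounds for other families of lifts may be found in \cite{Hu,MNP}, and the Gaussian fourth moment of dihedral forms on modular surfaces in \cite{HK}.

\section{Theta lifts from $U(1)$}
\label{lifts}

\subsection{Notation}

We fix $\K$ and $n$ as in Theorem \ref{main}, and let $\kappa=\dim_\R\K$. All implied constants may depend on them. For an anisotropic group $H$ over a number field $F$, we give $[H]=H(F)\backslash H(\A)$ its invariant probability measure.

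\subsubsection{Fields and groups}

Let $\delta^4=2$ and $F_0=\Q(\delta^2)$. Put $E_0=F_0$ if $\K=\R$ and $E_0=F_0(i)$ if $\K=\C$, and let $E=E_0(\delta)$. Give $E$ the involution with $\overline\delta=-\delta$ and $\overline i=-i$, and let $F$ be its fixed field, which is $F_0$ or $F_0(i\delta)$. The field $E$ is totally ramified at $2$ and unramified at the odd primes.

There is one place $v_0$ of $F$ at which $\delta^2=\sqrt2$. It splits in $E$, and $F_{v_0}=\K$. At the other archimedean places we have $\delta^2=-\sqrt2$, and $E/F$ becomes $\C/\R$.

Let $V=E^n$ with the Hermitian form $(w,w')=\sum w_a\overline{w_a'}$. Let $G=U(V)$ and $G'=SU(V)$, and let $Z\simeq U(1)$ be the center of $G$. These groups are compact at the archimedean places other than $v_0$, and hence anisotropic. We also regard $V$ as a symplectic space over $\Q$, with the form $\mathrm{tr}_{E/\Q}(\delta(w,w'))$. Because $\mathrm{tr}_{E/E_0}\delta=0$, the decomposition
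\[
V=Y\oplus\delta Y,\qquad Y=E_0^n,
\]
is a polarisation.

Write $V\otimes_\Q\R=V_0\oplus V_1$, where $V_0$ is the completion at $v_0$. Embed $E_0$ in $\K$ so that $\delta^2=\sqrt2$. We identify $V_0$ with $\K^n\oplus\K^n$ by
\begin{equation}
\label{coords}
w'+\delta w''\mapsto(x,y)=c\,(w'+2^{1/4}w'',\,w'-2^{1/4}w''),\qquad w',w''\in Y.
\end{equation}
The constant $c>0$ is chosen to make the symplectic form equal to $x\cdot y'-y\cdot x'$, where the dot is the real inner product on $\K^n=\R^N$. The group $G(F_{v_0})=GL(n,\K)$ acts by $g(x,y)=(gx,g^{*-1}y)$. If $T>0$ and $H$ lies in the space $\Herm$ of $n\times n$ Hermitian matrices over $\K$, we define symplectic maps
\[
a_T(x,y)=(T^{-1/2}x,T^{1/2}y),\qquad u_H(x,y)=(x,y-Hx).
\]
They satisfy $u_Ha_T=a_Tu_{H/T}$. We identify $\R$ with the scalar matrices in $\Herm$. Linear maps of $V_0$ will always be extended by the identity on $V_1$.

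\subsubsection{The Weil representation}

Let $\rho$ be the smooth Schr\"odinger representation of the adelic Heisenberg group of $V$, for a standard additive character of $\A_\Q/\Q$. We choose the sign of the character so that $V_0$ acts on Schwartz functions on $\K^n$ by
\[
\rho(x,y)f(\xi)=e^{2\pi i(y\cdot\xi-x\cdot y/2)}f(\xi-x).
\]
Let $\Theta$ be the theta functional, which is invariant under $\rho(V)$. If we expand the function $w\mapsto\Theta(\rho(w)\Phi)\overline{\Theta(\rho(w)\Phi')}$ on $V(\A)/V$ in a Fourier series and set $w=0$, we obtain (after scaling $\Theta$) the identity
\begin{equation}
\label{poisson}
\Theta(\Phi)\overline{\Theta(\Phi')}=\sum_{w\in V}\langle\rho(w)\Phi,\Phi'\rangle.
\end{equation}
We use the same notation for the tensor powers of $\rho$ and $\Theta$, for which (\ref{poisson}) holds with $V$ replaced by $V^k$.

Choose a unitary Hecke character of $E$ that extends the quadratic character of $E/F$ and is unramified at the odd places. This determines a Weil representation $\omega$ of $G(\A)$ such that $\omega(g)\rho(w)\omega(g)^{-1}=\rho(gw)$ and $G(F)$ fixes $\Theta$; see \cite[\S3.1]{GR}. At $v_0$ it is given by
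\begin{equation}
\label{geom}
\omega(g)f(\xi)=\nu(\det g)\,|\det g|^{-\kappa/2}f(g^{-1}\xi)
\end{equation}
for a unitary character $\nu$.

Let $\Phi_1$ be the unit Gaussian vector for $V_1$ on which the compact groups $G(F_v)$ act by characters. We have $\langle\rho(w)\Phi_1,\Phi_1\rangle=e^{-\pi|w|^2/2}$ for a Euclidean norm on $V_1$, and we give $V_0\oplus V_1$ the orthogonal sum of this norm and the standard one on $V_0$. At the finite places we realise $\rho$ on functions on $Y\otimes\A_{\Q,\fin}$, with $Y$ acting by translations. We let $\Phi_\fin$ be the normalised characteristic function of $\cO_{E_0}^n\otimes\widehat\Z$. At each odd place its component is the standard unramified vector attached to the self-dual lattice $\cO_E^n$. If $f$ is a radial Schwartz function on $\K^n$, we put
\[
\Phi(f)=f\otimes\Phi_1\otimes\Phi_\fin,\qquad\cM f(t)=\int_0^\infty f(s)s^{N/2-it}\frac{ds}s.
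\]

Let $K_\fin\subset G'(\A_\fin)$ be a compact open subgroup that fixes $\Phi_\fin$, is equal to $G'(\cO_v)$ at all odd $v$, and is small enough that $\Gamma=G'(F)\cap K_\fin$ is torsion free. Let $X=\Gamma\backslash S$, and let $o\in X$ be the image of the identity. By strong approximation, $X$ is the quotient of $[G']$ by $K_\fin$ and the standard maximal compact subgroup of $G'(F_\infty)$.

\subsubsection{Characters}

For a character $\chi$ of $[Z]$, define
\[
\theta_\chi(f)(g)=\int_{[Z]}\Theta(\omega(zg)\Phi(f))\,\overline\chi(z)\,dz.
\]
The restriction of $\theta_\chi(f)$ to $G'(\A)$ is a function on $X$, and all of its norms will be taken on $X$.

Write $Z(F_{v_0})=\R_{>0}\times\K^1$. Let $Z_c$ be the product of $\K^1$, the other archimedean components of $Z(\A)$, and a compact open subgroup of $Z(\A_\fin)$ that fixes $\Phi_\fin$ and is maximal at the odd places. This group acts on every $\Phi(f)$ by one fixed character. Let $\cX$ be the set of $\chi$ that restrict to this character, so that $\theta_\chi(f)=0$ for $\chi\notin\cX$. For $\chi\in\cX$ define $t_\chi\in\R$ by $\chi(s)=\nu(s^n)s^{-it_\chi}$ for $s\in\R_{>0}$. The image of $\R_{>0}$ in the compact group $[Z]/Z_c$ is open, and so it is compact and of finite index. It follows that
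\begin{equation}
\label{count}
\#\{\chi\in\cX:|t_\chi-t|\le1\}\ll1\qquad(t\in\R).
\end{equation}

\subsection{An Outline of the Proof}

We shall see that $\theta_\chi(f)$ is a multiple of a Hecke--Maass form $\psi_\chi$ that does not depend on $f$, and that its $L^2$ norm is about $|\cM f(t_\chi)|$. We take $f$ to be one of the Gaussians
\[
f_T^\pm(\xi)=(2/T)^{N/4}e^{\pi i(\pm1+i/T)|\xi|^2},\qquad T\ge1,
\]
which satisfy
\begin{equation}
\label{gauss}
\langle\rho(w)f_T^\pm,f_T^\pm\rangle=\exp\left(-\tfrac\pi2|a_Tu_{\pm1}w|^2\right),\qquad w\in V_0.
\end{equation}
With $\tau=\pm1+i/T$, the transform $\cM f_T^\pm(t)$ is a constant times
\[
T^{-N/4}\,\Gamma(N/4-it/2)\,(-\pi i\tau)^{-N/4+it/2}.
\]
Stirling's formula therefore gives
\begin{equation}
\label{mellin}
|\cM f_T^\pm(\pm T)|^2\asymp T^{-1},\qquad|\cM f_T^\pm(t)|^2\ll T^{-N/2}(1+|t|)^{N/2-1}e^{-|t|/2T}.
\end{equation}

By (\ref{poisson}) and (\ref{gauss}), the square of the theta function of $f_T^\pm$ is bounded by a weighted count of lattice points in a thin ellipsoid. The theta function can be as large as $T^{N/4}$, but we shall show that its mean along every orbit of $Z$ is at most $T^{N/4-1+\epsilon}$. Dividing by the $L^2$ norm $T^{-1/2}$ gives the upper bound in (\ref{mainsup}). At the point $o$, the ellipsoid lines up with the rational subspace $Y$ for a set of $z$ of measure $1/T$. By (\ref{count}) and (\ref{mellin}), the resulting peak is shared among only $O(T)$ characters, and this gives the lower bound.

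\subsection{Inner Products}

We shall use two forms of the Siegel--Weil formula. Let $U_k$ be the unitary group of the standard Hermitian form on $E^k$. It acts on $V^k=V\otimes_EE^k$, and for $\gamma\in U_k(F)$ we let $\omega(\gamma)$ be the associated operator on $\rho^{\otimes k}$ that fixes $\Theta$. If $n>2k$, then
\begin{equation}
\label{SW}
\int_{[G]}\Theta(\omega(g)\Psi)\overline{\Theta(\omega(g)\Psi')}\,dg=\sum_{\gamma\in U_k(F)}\langle\omega(\gamma)\Psi,\Psi'\rangle
\end{equation}
for $\Psi,\Psi'\in\rho^{\otimes k}$. The sum converges absolutely, and uniformly when $\Psi$ and $\Psi'$ are translated by a compact subset of $Z(\A)^k$. This is Weil's theorem \cite{We} for $U(k,k)$, in the doubled form used in \cite{Li}. The Eisenstein series is a sum over $U_k(F)$ because $E^k$ is anisotropic, so that every maximal isotropic subspace of its double is the graph of an isometry.

The second is the Rallis inner product formula. Let $\Sigma$ consist of the places of $F$ above $2$ and $\infty$. For $\chi\in\cX$ with $|t_\chi|$ large, it states that
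\begin{equation}
\label{rallis}
\int_{[G]}|\theta_\chi(f)|^2=c\,L^\Sigma(n/2,\mu_\chi)\prod_{v\in\Sigma}\int_{Z(F_v)}\langle\omega(z)\Phi_v,\Phi_v\rangle\,\overline\chi(z)\,dz.
\end{equation}
Here $\Phi_v$ are the components of $\Phi(f)$, and $c>0$ is independent of $\chi$ and $f$. The Hecke character $\mu_\chi$ of $E$ is the product of $a\mapsto\overline\chi(a/\overline a)$ with a fixed unitary character. For $n\ge3$, (\ref{rallis}) follows by unfolding (\ref{SW}) with $k=1$. For $n=2$ it follows from the extension of Weil's theorem in \cite{Ic}; see also \cite{GQT}.

The next lemma lets us apply these formulas on the connected manifold $X$.

\begin{lem}
\label{SU}
If $1\le k<n$, then $\int_X|\theta_\chi(f)|^{2k}=\int_{[G]}|\theta_\chi(f)|^{2k}$.
\end{lem}

\begin{proof}
By (\ref{poisson}), $|\theta_\chi(f)|^{2k}$ is an integral over a compact set of functions of the form $P(g)=\sum_{w\in V^k}\varphi(g^{-1}w)$, with $\varphi$ a Schwartz function on $V(\A)^k$. The average $\int_{[G']}P(g'g)\,dg'$ is a continuous function of $\det g\in[U(1)]$, and it suffices to show that it is constant. Let $\eta$ be a nontrivial character of $[U(1)]$. If we unfold $\int_{[G]}P(g)\eta(\det g)\,dg$, the contribution of the orbit of $w$ contains the factor $\int_{[G_w]}\eta(\det g)\,dg$. The stabiliser $G_w$ is the unitary group of the orthogonal complement of $k$ vectors. This complement is nonzero and nondegenerate, so $\det:G_w(\A)\to U(1)(\A)$ is onto and the factor vanishes.
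\end{proof}

\subsection{The Eigenfunctions}

Fix a large $t_0$. Let $\cX^*$ be the set of $\chi\in\cX$ with $|t_\chi|\ge t_0$ for which $\theta_\chi(f)\ne0$ for some radial $f$. We shall prove in \S\ref{sharp} that $\cX^*$ is infinite.

\begin{prop}
\label{forms}
For each $\chi\in\cX^*$ there is an $L^2$-normalised Hecke--Maass form $\psi_\chi$ on $X$ with $\lambda\asymp|t_\chi|$, and a number $c_\chi>0$, such that
\[
\theta_\chi(f)|_X=c_\chi\,\cM f(t_\chi)\,\psi_\chi
\]
for all radial $f$. We have $c_\chi=|t_\chi|^{o(1)}$, and $c_\chi\asymp1$ if $n\ge3$.
\end{prop}

\begin{proof}
We examine the factors in (\ref{rallis}). By (\ref{geom}) and the Mellin--Plancherel formula, the integral at $v_0$ is a constant times $|\cM f(t_\chi)|^2$. The other archimedean integrals are constant on $\cX$. The place above $2$ does not split in $E$, so $Z(F_v)$ is compact there, and $\chi_v$ is trivial on a fixed open subgroup. The integral at this place therefore takes finitely many values, and it is nonzero for $\chi\in\cX^*$.

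If $n\ge3$, the Euler product for $L^\Sigma(n/2,\mu_\chi)$ converges absolutely, and is bounded above and below. Suppose that $n=2$. The character $\mu_\chi$ has bounded conductor at the finite places, and its archimedean parameters are $O(|t_\chi|)$. The parameters at the two places above $v_0$ differ by an amount comparable to $|t_\chi|$, so neither $\mu_\chi$ nor $\mu_\chi^2$ is a power of the norm. The classical estimates at the edge of the critical strip (see \cite[Ch.~5]{IK}) then give
\[
(\log|t_\chi|)^{-C}\ll|L^\Sigma(1,\mu_\chi)|\ll(\log|t_\chi|)^C.
\]
By Lemma \ref{SU}, we have shown that $\|\theta_\chi(f)\|_2=c_\chi|\cM f(t_\chi)|$ with $c_\chi$ as stated. The linear map $f\mapsto\theta_\chi(f)|_X$ therefore factors through $\cM f(t_\chi)$, and this defines $\psi_\chi$.

Let $K$ be $SO(n)$ or $SU(n)$, and let $D$ be a $K$-invariant element of the enveloping algebra of $SL(n,\K)$. As $K$ is transitive on spheres, $\omega(D)f$ is radial. Hence $D\theta_\chi(f)=\theta_\chi(\omega(D)f)$ is a multiple of $\psi_\chi$. Moreover, $\cM f(t)$ is a constant times $\int f(\xi)|\xi|^{-N/2-it}d\xi$, so the eigenvalues are those of the spherical vector in the representation on functions homogeneous of degree $-N/2+it_\chi$. The Casimir operator acts on radial functions by a nonzero multiple of $(s\partial_s+N/2)^2-N^2/4$. It follows that $\lambda^2$ is a fixed multiple of $t_\chi^2+N^2/4$.

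Finally, let $v$ be odd. By Howe's theorem on unramified dual pairs (\cite{Ho}, \cite[Ch.~5]{MVW}), the $G(\cO_v)$-fixed vectors in $\omega_v$ are spanned by the $Z(F_v)$-translates of $\Phi_v$. By the Cartan decomposition, each double coset of $G'(\cO_v)$ in $G'(F_v)$ is normalised by $G(\cO_v)$. A spherical Hecke operator of $G'(F_v)$ therefore takes $\Phi_v$ to a combination of its $Z(F_v)$-translates, and so acts on $\theta_\chi(f)$ by a scalar.
\end{proof}

\section{Mean values of the height of a lattice}
\label{heights}

\subsection{Heights}

Fix a lattice $\Lambda=m^{-1}\cO_E^n\subset V$, where $m$ is a positive integer. Let $\sigma\in SL(2n,\K)$, acting on $V_0$. Note that $\sigma$ commutes with multiplication by $E_0$. If $L\subset V$ is an $E_0$-subspace, let $\cov_\sigma(L)$ be the covolume of $\sigma(L\cap\Lambda)$ in its real span, with $\cov_\sigma(0)=1$. Define
\[
\alpha_j(\sigma)=\max_{\dim_{E_0}L=j}\cov_\sigma(L)^{-1},\qquad\alpha(\sigma)=\max_{0\le j\le2n}\alpha_j(\sigma)\ge1.
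\]
We have $\alpha(\sigma'\sigma)\asymp\alpha(\sigma)$ for $\sigma'$ in a compact set, and $\alpha(a_T\sigma)\le T^{N/2}\alpha(\sigma)$ for $T\ge1$. We shall also need the standard inequality \cite[Lemma 5.6]{EMM}
\begin{equation}
\label{submod}
\cov_\sigma(L\cap L')\,\cov_\sigma(L+L')\le\cov_\sigma(L)\,\cov_\sigma(L').
\end{equation}

\begin{lem}
\label{points}
For $c>0$ we have $\sum_{w\in\Lambda}e^{-c|\sigma w|^2}\ll_c\alpha(\sigma)$.
\end{lem}

\begin{proof}
Let $\Omega$ be the set of $w\in\Lambda$ with $|\sigma w|\le1$. By taking differences, we see that every ball of radius $1/2$ contains at most $\#\Omega$ points of $\sigma\Lambda$. The sum is therefore $\ll\#\Omega$. Let $L$ be the $E_0$-span of $\Omega$. Multiplying $\Omega$ by a fixed basis of $\cO_{E_0}$ shows that the real span of $\sigma(L\cap\Lambda)$ is spanned by lattice vectors of bounded length. This lattice then has a fundamental domain of bounded diameter, so that $\#\Omega\ll\cov_\sigma(L)^{-1}$.
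\end{proof}

The main result of this section is the following.

\begin{prop}
\label{mean}
Let $J$ be either $\R$ or $\Herm$, and let $\beta=2\dim J/N$. For every bounded set $B\subset J$ and $\epsilon>0$, we have
\[
\int_B\alpha(a_Tu_H\sigma)^\beta\,dH\ll_{B,\epsilon}T^\epsilon\alpha(\sigma)^\beta
\]
for all $T\ge1$ and $\sigma\in SL(2n,\K)$.
\end{prop}

\subsection{The Case of a Single Subspace}

Fix a basis of $J$, and let $Q=[0,1)^{\dim J}$ be the associated cube. If $W\subset V_0$ is a subspace, let $|\sigma|_W$ be the factor by which $\sigma$ multiplies volumes in $W$.

\begin{lem}
\label{single}
We have $\int_Q|a_Mu_H|_W^{-\beta}\,dH\ll1$, uniformly for $M\ge1$ and all $\K$-subspaces $W\subset V_0$.
\end{lem}

\begin{proof}
We first take $J=\R$, so that $\beta=2/N$. The maps $a_Mu_s$ lie in the group $SL(2,\R)$ acting on $V_0=\R^2\otimes\R^N$, and $|\sigma|_W=|\sigma e|$ for a unit vector $e$ in the real exterior algebra of $V_0$. Fix a decomposition of this algebra into irreducible representations of $SL(2,\R)$. Each is a space of binary forms of some degree $l\le N$, and $e$ has a component $e'$ of norm $\asymp1$ in one of them. There is nothing to prove if $l=0$. Otherwise, factor $e'=e_1\cdots e_l$ into complex linear forms of norm $\asymp1$. The norm on forms of bounded degree is multiplicative up to constants, and so $|\sigma e|\gg\prod|\sigma e_a|$. We replace each $e_a$ by the larger of its real and imaginary parts and apply H\"older's inequality. It then suffices to show that
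\[
\int_0^1\frac{ds}{x^2/M+M(y-sx)^2}\ll1
\]
when $x^2+y^2=1$. If $|x|\ge1/3$ the integral is at most $\pi/x^2$. If $|x|<1/3$ then $|y-sx|\ge1/2$, and the bound is clear.

We now take $J=\Herm$. Here $\beta$ is an integer, namely $n+1$ if $\K=\R$ and $n$ if $\K=\C$. In both cases we have
\begin{equation}
\label{beta}
\kappa(\beta-n+1)=2.
\end{equation}
A symplectic map has the same volume factor on $W$ as on its symplectic complement, so we may assume that $j=\dim_\K W\le n$. The number $|a_Mu_H|_W^{-1}$ is proportional to the volume of $\{w\in W:|a_Mu_Hw|\le1\}$. After rescaling, this gives
\[
|a_Mu_H|_W^{-1}\ll M^{\kappa j/2}\,\Vol\{(x,y)\in W:|x|\le1,\ |y-Hx|\le1/M\}.
\]
An orthonormal basis of $W$ identifies $W^\beta$ with the space of $j\times\beta$ matrices $\xi$ over $\K$. Let $x(\xi)$ and $y(\xi)$ be the two $n\times\beta$ matrices of co-ordinates of the corresponding vectors. Raising the last inequality to the power $\beta$, we obtain
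\begin{equation}
\label{xiint}
\int_Q|a_Mu_H|_W^{-\beta}dH\ll M^{\kappa j\beta/2}\int_{\|\xi\|\le C}\Vol(Q_\xi)\,d\xi,
\end{equation}
where $C$ is a constant and $Q_\xi=\{H\in Q:\|y(\xi)-Hx(\xi)\|\le C/M\}$.

Suppose that $Q_\xi$ contains a point $H_0$. Let $s_1\ge\dots\ge s_j$ be the singular values of $\xi$, and $s_a'$ those of $x(\xi)$. For every $b\in\K^\beta$ we have $|\xi b|\ll|x(\xi)b|+|b|/M$, and so $Ms_a\ll1+Ms_a'$ by the minimax principle. If $H\in Q_\xi$, then $H-H_0$ is bounded and $\|(H-H_0)x(\xi)\|\ll1/M$. In an orthonormal basis of left singular vectors of $x(\xi)$, the $a$th column of $H-H_0$ is therefore $\ll(1+Ms_a')^{-1}\ll(Ms_a)^{-1}$ for $a\le j$. This column has $1+\kappa(n-a)$ real co-ordinates on or below the diagonal, so
\[
\Vol(Q_\xi)\ll\prod_{a=1}^j(Ms_a)^{-1-\kappa(n-a)}.
\]
The density of the singular values under Lebesgue measure on $\xi$ is a constant times
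\[
\prod_as_a^{\kappa(\beta-j+1)-1}\prod_{a<b}(s_a^2-s_b^2)^\kappa\le\prod_as_a^{\kappa(\beta+j-2a+1)-1}.
\]
We substitute these bounds in (\ref{xiint}) and use (\ref{beta}). The total power of $s_a$ is $\kappa(j-a)\ge0$, and the total power of $M$ is $-\kappa j(n-j)/2\le0$. The lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{mean}}

Let $M\ge2$ be an integer, and let $Q_M$ be the set of points of $Q$ with co-ordinates in $M^{-1}\Z$. For a function $\phi$ on $SL(2n,\K)$, define
\[
A_M\phi(\sigma)=\frac1{\#Q_M}\sum_{H\in Q_M}\phi(a_Mu_H\sigma).
\]
The relation $u_Ha_M=a_Mu_{H/M}$ and expansion in base $M$ show that $A_M^l=A_{M^l}$. It also gives $a_Mu_{H+H'}=u_{MH'}a_Mu_H$. For the functions $\alpha^\beta$ and $\cov(L)^{-\beta}$, the average over $Q_M$ is therefore comparable to the integral over $Q$, with constants independent of $M$.

If $L$ is an $E_0$-subspace of $V$, its real span is the orthogonal sum of a $\K$-subspace $L_0\subset V_0$ and a subspace of $V_1$. It follows that $\cov_{\sigma'\sigma}(L)=|\sigma'|_{\sigma L_0}\cov_\sigma(L)$. By Lemma \ref{single}, there is $C_0\ge1$, independent of $M$ and $L$, such that
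\begin{equation}
\label{oneL}
A_M(\cov(L)^{-\beta})\le C_0\,\cov(L)^{-\beta}.
\end{equation}

Choose $C_M\ge1$ so that the maps $a_Mu_H$ with $H\in Q$ change all covolumes by a factor between $C_M^{-1}$ and $C_M$. We claim that for $0<j<2n$,
\begin{equation}
\label{system}
A_M\alpha_j^\beta\le C_0\,\alpha_j^\beta+C_M^{2\beta}\max_{1\le l\le\min(j,2n-j)}(\alpha_{j-l}\alpha_{j+l})^{\beta/2}.
\end{equation}
Fix $\sigma$, and let $L$ realise the maximum in $\alpha_j(\sigma)$. Suppose that every other subspace $L'$ of dimension $j$ has $\cov_\sigma(L')\ge C_M^2\cov_\sigma(L)$. Then $L$ also realises $\alpha_j(a_Mu_H\sigma)$ for all $H\in Q$, and (\ref{system}) follows from (\ref{oneL}). If some $L'$ fails this condition, then (\ref{submod}) gives $\alpha_j(\sigma)^2\le C_M^2\alpha_{j-l}(\sigma)\alpha_{j+l}(\sigma)$ with $l=j-\dim(L\cap L')\ge1$. In this case (\ref{system}) follows from $\alpha_j(a_Mu_H\sigma)\le C_M\alpha_j(\sigma)$.

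The functions $\alpha_0$ and $\alpha_{2n}$ are constant. Let $q(j)=j(2n-j)$, and for $0<\eta<1$ put $\phi=\sum_j\eta^{q(j)}\alpha_j^\beta$. Because $q(j)=l^2+\frac12(q(j-l)+q(j+l))$, we have
\[
\eta^{q(j)}(\alpha_{j-l}\alpha_{j+l})^{\beta/2}\le\eta\,\phi.
\]
If $\eta$ is small in terms of $M$, (\ref{system}) then gives $A_M\phi\le2C_0\phi$. Iterating this, we obtain
\[
\int_Q\alpha(a_{M^l}u_H\sigma)^\beta dH\ll_M(2C_0)^l\alpha(\sigma)^\beta.
\]
If we fix $M$ with $M^\epsilon\ge2C_0$, this proves the proposition when $B=Q$ and $T$ is a power of $M$. A general $T$ lies within a factor of $M$ of such a power, and a general $B$ is covered by finitely many translates of $Q$. \qed

\section{Bounds for $L^p$ norms}

\subsection{Upper Bounds}

\begin{prop}
\label{upper}
For all $\chi\in\cX$, $T\ge1$, and $1\le p\le\infty$, we have
\[
\|\theta_\chi(f_T^\pm)\|_p\ll_\epsilon T^\epsilon\left(1+T^{N/4-1-d/p}\right).
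\]
\end{prop}

\begin{proof}
Choose compact sets $\Omega\subset SL(n,\K)$ and $\Omega_Z\subset Z(\A)$ that map onto $X$ and $[Z]$. The finite components of the elements of $\Omega_Z$ take $\Phi_\fin$ to finitely many vectors $\Phi'$. We choose $\Lambda$ so that $\langle\rho(w)\Phi',\Phi'\rangle=0$ for all of these vectors and all $w\in V\setminus\Lambda$.

Let $h\in\Omega$ and $z\in\Omega_Z$, and let $b$ be the component of $z$ in $\R_{>0}$. The other archimedean components of $z$ act on $\Phi(f_T^\pm)$ by scalars. Equations (\ref{poisson}) and (\ref{gauss}) and Lemma \ref{points} give
\[
|\Theta(\omega(zh)\Phi(f_T^\pm))|^2\le\sum_{w\in\Lambda}\exp\left(-\tfrac\pi2|a_Tu_{\pm1}b^{-1}h^{-1}w|^2\right)\ll\alpha(a_Tu_{\pm1}b^{-1}h^{-1}).
\]
The central element $b^{-1}$ acts on $V_0$ as $a_{b^2}$, so the last expression is comparable to $\alpha(a_Tu_sh^{-1})$ with $s=\pm b^{-2}$. There is therefore a compact interval $I\subset\R\setminus\{0\}$ such that
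\begin{equation}
\label{pointwise}
|\theta_\chi(f_T^\pm)(h)|\ll\int_I\alpha(a_Tu_sh^{-1})^{1/2}ds.
\end{equation}

We divide this integral according to the size of $\alpha$. If $R$ is a power of $2$, let $m_R(h)$ be the measure of the set of $s\in I$ with
\[
R\le\alpha(a_Tu_sh^{-1})^{2/N}<2R.
\]
Only $1\le R\ll T$ can occur, and (\ref{pointwise}) is $\ll\sum_RR^{N/4}m_R(h)$. Proposition \ref{mean} with $J=\R$ and $\sigma=h^{-1}$ gives
\begin{equation}
\label{Linf}
\|m_R\|_{L^\infty(\Omega)}\ll T^\epsilon R^{-1}.
\end{equation}
Next, we have $a_Tu_sh^{-1}=h^{-1}a_Tu_H$ with $H=s(hh^*)^{-1}$. The map $(s,hK)\mapsto H$ is a diffeomorphism from $\R^\times\times S$ onto the definite matrices in $\Herm$, and in particular $\dim\Herm=d+1$. Proposition \ref{mean} with $J=\Herm$ and $\sigma=1$ therefore gives
\begin{equation}
\label{Lone}
\|m_R\|_{L^1(\Omega)}\ll T^\epsilon R^{-d-1}.
\end{equation}
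Interpolating between (\ref{Linf}) and (\ref{Lone}), we have $\|m_R\|_p\ll T^\epsilon R^{-1-d/p}$. The proposition follows by summing over $R$.
\end{proof}

Let $\chi\in\cX^*$, and choose $T$ and the sign so that $t_\chi=\pm T$. Proposition \ref{forms} and (\ref{mellin}) show that $\theta_\chi(f_T^\pm)$ is $\psi_\chi$ times a number of size $T^{-1/2+o(1)}$. We therefore have the following bound for every member of the family.

\begin{cor}
\label{uppercor}
For all $\chi\in\cX^*$ and $1\le p\le\infty$, we have
\[
\|\psi_\chi\|_p\ll_\epsilon|t_\chi|^\epsilon\left(|t_\chi|^{1/2}+|t_\chi|^{(N-2)/4-d/p}\right).
\]
\end{cor}

\subsection{Sharpness}
\label{sharp}

\begin{lem}
\label{peak}
If $T$ is large, and $b\in\R_{>0}\subset Z(F_{v_0})$ satisfies $|b-1|\le1/T$, then
\[
|\Theta(\omega(b)\Phi(f_T^+))|^2\gg T^{N/2}.
\]
\end{lem}

\begin{proof}
Put $\|w\|=|a_Tu_1b^{-1}w|$. By (\ref{poisson}) and (\ref{gauss}), the left hand side is equal to
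\begin{equation}
\label{peaksum}
\sum_{w\in\Lambda}\langle\rho(w)\Phi_\fin,\Phi_\fin\rangle\,e^{-\pi\|w\|^2/2}.
\end{equation}
Write $w=w'+\delta w''$ with $w',w''\in Y$, and let $|\cdot|_0$ and $|\cdot|_1$ be the Euclidean norms on $Y$ at the two archimedean places of $E_0$. Our assumption on $b$ implies that $\|w\|\asymp|a_Tu_1w|$. By (\ref{coords}), this gives
\[
\|w\|^2\asymp T^{-1}|w'|_0^2+|w'|_1^2+T|w''|_0^2+|w''|_1^2.
\]

Suppose that $w\in\Lambda$ and $w''\ne0$. Taking the norm of a nonzero co-ordinate of $w''$ shows that $|w''|_0|w''|_1\gg1$, and so $\|w\|^2\gg T^{1/2}$. By Lemma \ref{points}, these terms contribute $O(T^{N/2}e^{-cT^{1/2}})$ to (\ref{peaksum}) for some $c>0$.

If $w\in Y$, the coefficient $\langle\rho(w)\Phi_\fin,\Phi_\fin\rangle$ is $1$ for $w\in\cO_{E_0}^n$ and $0$ otherwise. The lattice $\cO_{E_0}^n$ has covolume $\asymp T^{-N/2}$ with respect to $\|\cdot\|$. We apply Poisson summation to these terms. As all terms of the dual sum are positive, their contribution is $\gg T^{N/2}$.
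\end{proof}

\begin{prop}
\label{lower}
For every $\epsilon>0$ there are infinitely many $\chi\in\cX^*$ with
\[
|\psi_\chi(o)|\ge|t_\chi|^{(N-2)/4-\epsilon}.
\]
\end{prop}

\begin{proof}
The function $|\Theta(\omega(z)\Phi(f_T^+))|$ is invariant under $Z_c$, so the bound of Lemma \ref{peak} holds on a subset of $[Z]$ of measure $\gg1/T$. Parseval's identity on $[Z]$ gives
\begin{equation}
\label{parseval}
\sum_{\chi\in\cX}|\theta_\chi(f_T^+)(o)|^2\gg T^{N/2-1}.
\end{equation}
Suppose that the proposition fails for some $\epsilon<1/2$. Only finitely many $\chi\in\cX$ then satisfy the stated inequality or have $|t_\chi|<t_0$. By Proposition \ref{upper}, they contribute $O(T^{N/2-2+\epsilon})$ to (\ref{parseval}). By Proposition \ref{forms}, (\ref{count}), and (\ref{mellin}), the others contribute
\[
\ll T^{-N/2}\sum_{\chi\in\cX^*}|t_\chi|^{N-2-\epsilon}e^{-|t_\chi|/2T}\ll T^{N/2-1-\epsilon}.
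\]
This contradicts (\ref{parseval}) for large $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{lower} and (\ref{count}), we may choose $\chi_j\in\cX^*$ with $|t_{\chi_j}|\to\infty$ such that $\psi_j=\psi_{\chi_j}$ satisfies $|\psi_j(o)|\ge|t_{\chi_j}|^{(N-2)/4-1/j}$. Recall that $\lambda_j\asymp|t_{\chi_j}|$. The second term in Corollary \ref{uppercor} is at least as large as the first when $d/p\le(N-4)/4$. This proves (\ref{mainsup}), and the upper bound in (\ref{mainp}).

Elliptic regularity on balls of radius $1/\lambda_j$ gives $\|\nabla\psi_j\|_\infty\ll\lambda_j\|\psi_j\|_\infty$. We therefore have $|\psi_j|\ge\|\psi_j\|_\infty/2$ on a ball of radius $\gg1/\lambda_j$. It follows that $\|\psi_j\|_p\gg\lambda_j^{-d/p}\|\psi_j\|_\infty$, which is the lower bound in (\ref{mainp}).
\end{proof}

\section{Moments}

We shall prove Theorem \ref{moments} for any sequence of $\chi\in\cX^*$ with $|t_\chi|\to\infty$. Its hypothesis implies that $n\ge3$. Fix a nonzero, nonnegative function $\phi\in C_0^\infty(\R_{>0})$, and put
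\[
f_t(\xi)=\phi(|\xi|)\,|\xi|^{it},\qquad\Psi_t=\Phi(f_t)^{\otimes k}.
\]
Let $t=t_\chi$ and $\theta=\theta_\chi(f_t)$. As $\cM f_t(t)$ is a positive constant, Proposition \ref{forms} shows that $\theta$ is a multiple of $\psi_\chi$ with $\|\theta\|_2\asymp1$. It therefore suffices to prove that
\begin{equation}
\label{goal}
\|\theta\|_{2k}^{2k}=k!\,\|\theta\|_2^{2k}+o(1).
\end{equation}

Let $\mathcal F\subset Z(\A)$ be a relatively compact fundamental domain for $Z(F)$. For $z\in Z(\A)^k$, write $\omega(z)=\bigotimes\omega(z_a)$ and $\chi(z)=\prod\chi(z_a)$. Lemma \ref{SU} and (\ref{SW}) give
\begin{equation}
\label{expand}
\|\theta\|_{2k}^{2k}=\int_{\mathcal F^k}\int_{\mathcal F^k}\sum_{\gamma\in U_k(F)}\langle\omega(\gamma)\omega(z)\Psi_t,\omega(z')\Psi_t\rangle\,\overline\chi(z)\chi(z')\,dz\,dz'.
\end{equation}
The monomial matrices in $U_k(F)$ are the products of an element of $Z(F)^k$ with a permutation matrix. A permutation matrix acts by permuting the tensor factors, because this operator fixes $\Theta$. By the case $k=1$ of (\ref{expand}), the monomial matrices therefore contribute exactly $k!\,\|\theta\|_2^{2k}$.

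Now consider a general $\gamma$. The matrix coefficient in (\ref{expand}) is a product of local factors, and only the one at $v_0$ depends on $t$. At this place $\gamma$ preserves the two summands of $V_0^k=(\K^n)^k\oplus(\K^n)^k$. Up to a scalar, it therefore acts on functions of $\xi=(\xi_1,\dots,\xi_k)\in(\K^n)^k$ by a substitution $\xi\mapsto\xi g$. Here $g\in GL(k,\K)$ is monomial only if $\gamma$ is. Up to a scalar of modulus one, the factor at $v_0$ is
\begin{equation}
\label{osc}
\int_{(\K^n)^k}A(\xi)e^{itP(\xi)}d\xi,\qquad P(\xi)=\sum_{a=1}^k\log\frac{|(\xi g)_a|}{|\xi_a|}.
\end{equation}
The amplitude $A$ is nonnegative, and depends on $\gamma$, $z$, and $z'$ but not on $t$. It has compact support in the connected open set on which all the $\xi_a$ and $(\xi g)_a$ are nonzero.

It follows that each term of (\ref{expand}) is bounded by the absolute value of the same term with $\Psi_0$ in place of $\Psi_t$. These bounds are summable and integrable, by the absolute convergence of (\ref{SW}). By dominated convergence, it remains to show that (\ref{osc}) tends to $0$ for each fixed $z$, $z'$, and nonmonomial $\gamma$.

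If $P$ were constant, the polynomials $\prod|(\xi g)_a|^2$ and $\prod|\xi_a|^2$ would be proportional. Comparing their zero sets would then show that $g$ is monomial. Hence $P$ is a nonconstant real analytic function, and its critical set has measure zero. The pushforward of $A(\xi)d\xi$ under $P$ is therefore absolutely continuous, and (\ref{osc}) tends to $0$ by the Riemann--Lebesgue lemma. This proves (\ref{goal}), and Theorem \ref{moments}. \qed

\end{document}
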